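# Time-Periodic Einstein–Klein–Gordon Bifurcations Of Kerr That End At Rotating Boson Stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Klein–Gordon mass $\mu>0$, every azimuthal number $m\neq0$ and every frequency slightly below $\mu$, we construct a global curve of time-periodic hairy black holes. The curve starts on a Kerr spacetime and accumulates only on globally regular rotating boson stars. Along it, the fraction of the angular momentum carried by the scalar field takes every value in $(0,1)$. We also show that every rotating sub-extremal Kerr spacetime bifurcates for every $m\ne0$, and that there are hairy black holes with arbitrarily many nodal domains. These results answer two questions of Chodosh and Shlapentokh-Rothman.

## 1. Introduction

In vacuum, the sub-extremal Kerr exteriors $g_{a,M}$, $|a|<M$, are expected to exhaust the stationary, asymptotically flat black holes with a non-degenerate horizon. In axisymmetry this is the theorem of Carter and Robinson [C, R]. The picture changes when gravity is coupled to a complex scalar field of mass $\mu>0$. The Einstein–Klein–Gordon equations read
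$$\mathrm{Ric}(g)=\mathrm{Re}(d\Psi\otimes d\overline\Psi)+\tfrac12\mu^2|\Psi|^2g,\qquad \Box_g\Psi=\mu^2\Psi.\tag{1.1}$$
One looks for a stationary, axisymmetric, asymptotically flat metric and a field
$$\Psi=e^{-i\omega t+im\phi}\psi(\rho,z),\qquad \psi\text{ real},\quad m\in\mathbb Z\setminus\{0\}.\tag{1.2}$$
Consider a smooth solution of this kind in which $\psi\not\equiv0$ decays exponentially. We call it a *hairy black hole* if it is bounded by a non-degenerate bifurcate Killing horizon, up to which $\Psi$ is smooth. We call it a *boson star* if it is defined on all of $\mathbb R^4$.

The amount of hair is measured by $q=mQ/J$. Here $J$ is the angular momentum and $Q$ is the particle number, normalized so that boson stars have $q=1$. Herdeiro and Radu [HR] found numerically that hairy black holes interpolate between Kerr and rotating boson stars.

The first existence proof is due to Chodosh and Shlapentokh-Rothman [CS]. Their families stay close to Kerr, so that $|q|\ll1$. They require $|m|$ to be large and have $\psi>0$. At fixed $\mu$, they issue from a set of Kerr parameters of positive measure. Open problem 1 of [CS] asks for a family along which $q$ takes every value in $(0,1)$, and for an analysis of the limit $q\to1$. Open problem 2 asks for arbitrary $m$ and arbitrarily many nodal domains.

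Our main result solves the first problem, for every $m$.

**Theorem 1.1.** *Let $\mu>0$ and $m\in\mathbb Z\setminus\{0\}$. There is $\epsilon_0(m)>0$ such that, whenever $0<\mu^2-\omega^2<\epsilon_0^2\omega^2$, there is a continuous curve $(g_s,\Psi_s)$, $s\in[0,\infty)$, of solutions of (1.1)–(1.2), all with the same $\mu,\omega,m$, and with the following properties.*

1. *$g_0$ is a Kerr exterior with $0<|a|<M$, and $\Psi_0=0$. The curve is real-analytic near $s=0$, and $s^{-1}\Psi_s$ tends to a non-zero time-periodic Klein–Gordon field on $g_0$.*
2. *For $s>0$, $(g_s,\Psi_s)$ is a hairy black hole with $0<q<1$ and with $\psi_s>0$ for $\rho>0$.*
3. *As $s\to\infty$, the horizon area tends to $0$ and $q\to1$. In particular, $q$ takes every value in $(0,1)$.*
4. *Every sequence $s_i\to\infty$ has a subsequence along which the solutions converge to a boson star with $J=mQ\neq0$. The convergence is smooth on compact sets disjoint from the line $\rho=z=0$.*

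**Corollary 1.2.** *Rotating boson stars exist for every $\mu>0$ and every $m\neq0$.*

The black holes of Theorem 1.1 rotate slowly, but the local part of the theorem holds throughout the Kerr family. A *cloud* is a non-zero solution (1.2) of $\Box\Psi=\mu^2\Psi$ on Kerr which is regular at the horizon and decays exponentially. We require $\mu>|\omega|$, and that $\omega/m$ be the angular velocity of the horizon. A cloud is *simple* if it is even or odd in $z$, and is unique up to scale among clouds with the same $\mu$, $m$ and parity.

**Theorem 1.3.** *Let $0<|a|<M$ and $m\ne0$. Then $g_{a,M}$ carries simple clouds of both parities. For every simple cloud $\hat\psi$ there is a real-analytic family $(g_\delta,\Psi_\delta)$, $|\delta|<\delta_0$, with the same $\mu$ and $m$ as $\hat\psi$. It consists of hairy black holes for $\delta\ne0$, and it satisfies $g_0=g_{a,M}$ and $\delta^{-1}\psi_\delta\to\hat\psi$.*

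Our last result solves the second problem.

**Theorem 1.4.** *For every $\mu>0$, $m\neq0$ and $n\geq0$ there is a hairy black hole for which, in $\{\rho>0\}$, the set $\{\psi\ne0\}$ has at least $n+1$ components and $\{\psi=0\}$ has at least $n$.*

**Remark 1.1.** Continuity and analyticity refer to the Banach spaces of Section 4.

### 1.1. Background

*Linear fields.* Clouds were found by Hod [H] on extremal Kerr and constructed on sub-extremal Kerr by Shlapentokh-Rothman [S]. Their hydrogen-like spectrum and its fine structure are familiar in physics [BCP].

*Boson stars and hairy black holes.* Spherical boson stars were constructed by Bizoń and Wasserman [BW]; see [CNS] for recent non-relativistic results. Hairy black holes with nodes or with higher $m$ were computed in [WLW, DHR]. The rigorous bifurcations of Jabiri [J] and Zheng [Z] concern Vlasov matter and spherical anti-de Sitter black holes, respectively. We know of no earlier existence proof for rotating boson stars, or for a branch joining them to Kerr.

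### 1.2. Directions for Further Study

Three questions are left open. We do not show that the limit in Theorem 1.1(4) is independent of the subsequence. We do not treat the global problem when $|\omega|$ is far from $\mu$. We also do not treat clouds that are not simple.

## 2. Overview of the Proof

**The metric.** We renormalize around a Schwarzschild metric of mass $\gamma$. Our norms allow gradients to blow up like $\rho^{-1/2}$. As a result, the axis, the horizon and the poles need no separate treatment, and the estimates are uniform as $\gamma\to0$. As in [We, CS], we read singular operators as Laplacians in higher dimensions.

**The conformal factor.** We obtain it from a Dirichlet problem that builds in the absence of conical singularities. This is why $m$ need not be large. The Einstein equations that we omit form a holomorphic function, an observation we take from Wiseman [Wi]. We show afterwards that this function vanishes.

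**Global continuation.** For $\omega$ near $\mu$, the metric is an analytic function of $\gamma$ and the scalar field. What remains is a compact analytic equation, to which the global bifurcation theory of Dancer and Buffoni–Toland applies.

**The Newtonian limit.** As $\omega\to\mu$, this equation becomes the Schrödinger–Newton equation with a point mass. (Compare the use of Newtonian limits for Vlasov matter in [AKR].) We prove an a priori bound for all its positive solutions. This leaves $\gamma\to0$ as the only way for the curve to end, and no uniqueness or non-degeneracy is needed.

## 3. Metric Quantities and Equations

### 3.1. Metric ansatz

After reflecting $t$ and $\phi$, we may assume $m,\omega>0$. Put $\Omega=\omega/m$ and $\mathscr B=\{x=(\rho,z):\rho>0\}$. We write $\nabla$ and $\mathrm{div}$ for the flat operators on $\mathscr B$. The operator $\Delta_n=\partial_\rho^2+(n-2)\rho^{-1}\partial_\rho+\partial_z^2$ is the Laplacian on axisymmetric functions on $\mathbb R^n$. For $n\ge3$ the line $\rho=0$ is removable for bounded solutions and subsolutions, a fact we use freely.

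Following Bardeen [B], let
$$g=-e^{2\nu}dt^2+\sigma^2e^{-2\nu}(d\phi-w\,dt)^2+e^{2\lambda}(d\rho^2+dz^2),\tag{3.1}$$
$$P=e^{-2\nu}(\omega-mw)^2,\qquad S=m^2\sigma^{-2}e^{2\nu},\qquad\Theta=\sigma^2e^{-4\nu}|\nabla w|^2.$$
Let $G$ be the $(t,\phi)$ block of $g$. Along the orbits, the Ricci endomorphism is $-\frac12\sigma^{-1}e^{-2\lambda}\mathrm{div}(\sigma G^{-1}\nabla G)$. On the base, the Ricci tensor is
$$-(\Delta_2\lambda)\delta_{ij}-(\mathrm{Hess}\log\sigma)_{ij}-\tfrac14\mathrm{tr}(G^{-1}\partial_iG\,G^{-1}\partial_jG).$$
The mixed components vanish. Hence (1.1) is equivalent to
$$\Delta_2\sigma=\sigma e^{2\lambda}(P-S-\mu^2)\psi^2,\tag{3.2}$$
$$\sigma^{-1}\mathrm{div}(\sigma\nabla\nu)=\tfrac12\Theta+e^{2\lambda}(P-\tfrac12\mu^2)\psi^2,\tag{3.3}$$
$$\mathrm{div}(\sigma^3e^{-4\nu}\nabla w)=-2m\sigma e^{2\lambda-2\nu}(\omega-mw)\psi^2,\tag{3.4}$$
$$\Delta_2(\lambda+\nu)=-|\nabla\nu|^2+\tfrac34\Theta-\tfrac12|\nabla\psi|^2+\tfrac12e^{2\lambda}(P+S-\mu^2)\psi^2,\tag{3.5}$$
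$$\sigma^{-1}\mathrm{div}(\sigma\nabla\psi)+e^{2\lambda}(P-S-\mu^2)\psi=0,\tag{3.6}$$
together with $h=0$. Here $\partial=\partial_z-i\partial_\rho$ and $h=\sigma\big(\mathrm{Ric}(\partial,\partial)-(\partial\psi)^2\big)$. With $\sigma=\rho e^b$,
$$e^{-b}h=2(\rho\,\partial b-i)\,\partial(\lambda+\nu-b)-\rho\left[\partial^2b-(\partial b)^2+2(\partial\nu)^2-\tfrac12\sigma^2e^{-4\nu}(\partial w)^2+(\partial\psi)^2\right].\tag{3.7}$$

Suppose that (3.2)–(3.6) hold. The difference between the Einstein and energy-momentum tensors is then a trace-free tensor on the base. By the Bianchi identity and (3.6), its product with $\sigma$ is divergence-free. Thus **$h$ is a holomorphic function of $z+i\rho$.**

### 3.2. The Schwarzschild background

For $\gamma\ge0$, define $r\geq2\gamma$, $\theta$ and $N$ by
$$\rho=rN\sin\theta,\qquad z=(r-\gamma)\cos\theta,\qquad N^2=1-2\gamma/r.$$
Put $\langle r\rangle=1+r$ and
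$$R=r\sin\theta,\quad\tau=\frac\rho r,\quad E=\Big(N^2+\frac{\gamma^2}{r^2}\sin^2\theta\Big)^{-1},\quad p=1+\frac{2\gamma}r+\frac{4\gamma^2}{r^2},\quad y=pN^2=1-\frac{8\gamma^3}{r^3}.$$
The Schwarzschild metric has $\sigma=\rho$, $e^\nu=N$ and $e^{2\lambda}=E$. On $\rho=0$, the horizon is $|z|\le\gamma$ and the axis is $|z|\ge\gamma$. We have
$$\Delta_3=Er^{-2}\left[\partial_r\,r^2N^2\partial_r+(\sin\theta)^{-1}\partial_\theta\sin\theta\,\partial_\theta\right].\tag{3.8}$$
Also $\Delta_3\log N=\Delta_3\log R=0$, $\mathrm{div}(\rho^3N^{-4}\nabla y)=0$, $|\nabla r|^2=EN^2\le1$ and $|\nabla R|^2\le E$.

Since $r\sim\gamma+|x|$ and $E^{-1}\sim N^2+\sin^2\theta$, the following hold uniformly in $\gamma$:
$$\rho|\nabla\log N|\lesssim\frac\gamma r,\quad\rho|\nabla\log y|\lesssim\frac{\gamma^3}{r^3},\quad E\lesssim\frac1\tau,\quad EN^2\sin^\beta\theta\lesssim\tau^{\beta/2}\quad(0<\beta\le2).\tag{3.9}$$

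## 4. Renormalized Quantities, Equations, and Norms

### 4.1. The renormalized equations

The unknowns are $\mathfrak m=(b,u,v,k)$ and $f$, defined by
$$\sigma=\rho e^b,\quad e^\nu=Ne^u,\quad\omega-mw=\omega y(1+v),\quad e^{2\lambda}=Ee^{2k-2u},\quad\psi=\omega^{-2}e^{-b/2}f.$$
Then
$$P=\omega^2p^2N^2e^{-2u}(1+v)^2,\qquad e^{2\lambda}S=m^2ER^{-2}e^{2k-2b},$$
$$\Theta=\Omega^2\rho^2p^2e^{2b-4u}|(1+v)\nabla\log y+\nabla v|^2.$$
With $L=\Delta_5+2\nabla\log p\cdot\nabla$, equations (3.2)–(3.5) become
$$\Delta_4b=-|\nabla b|^2+e^{2\lambda}(P-S-\mu^2)\psi^2=:F_b,\tag{4.1}$$
$$\Delta_3u=-\nabla b\cdot\nabla(\log N+u)+\tfrac12\Theta+e^{2\lambda}(P-\tfrac12\mu^2)\psi^2,\tag{4.2}$$
$$Lv=-\nabla(3b-4u)\cdot\big((1+v)\nabla\log y+\nabla v\big)+2e^{2\lambda}S\psi^2(1+v),\tag{4.3}$$
$$\Delta_2k=-\nabla u\cdot\nabla(2\log N+u)+\tfrac34\Theta-\tfrac12|\nabla\psi|^2+\tfrac12e^{2\lambda}(P+S-\mu^2)\psi^2.\tag{4.4}$$
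The metric unknowns are always even in $z$. So is $f$, except in Section 9.2. On $\rho=0$ we impose
$$k=b\quad(|z|\ge\gamma),\qquad k-2u=(b-2u)(0,\gamma)\quad(|z|\le\gamma).\tag{4.5}$$
These data are continuous at $z=\pm\gamma$. Finally, given (4.1), equation (3.6) becomes
$$Af=\mathcal Pf,\qquad A=-\Delta_3+E(1+m^2R^{-2}),\tag{4.6}$$
$$\mathcal P=e^{2\lambda}(P-S-\mu^2)+E(1+m^2R^{-2})-\tfrac12F_b+\tfrac1{2\rho}\partial_\rho b-\tfrac14|\nabla b|^2.$$

### 4.2. The function spaces

Define the weights
$$W=\tau^{1/2}W_0(r),\qquad W_0=(\gamma/r)^{1/2}+r^{1/2}\langle r\rangle^{-1},\qquad j=(1+\omega^2r)^{-1},$$
$$\Gamma_\beta=R^\beta\langle r\rangle^{-5-2\beta},\qquad\Lambda=E(1+R^{-2})+\rho^{-2}\tau^{1/2}.$$
For $\chi\in C^1(\mathscr B)$ set
$$\|\chi\|_{\mathcal X}=\sup\left(\langle r\rangle^{1/2}|\chi|+W^{-1}\rho|\nabla\chi|\right),\qquad\|\chi\|_{\mathcal Y}=\sup\,\langle r\rangle^{1/2}j^{-1}\left(|\chi|+\tau^{-1/2}\rho|\nabla\chi|\right),$$
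$$\|\chi\|_{\mathcal E_\beta}=\sup\left(\Gamma_\beta^{-1}|\chi|+\rho^{1-\beta/2}\langle r\rangle^{2+2\beta}|\nabla\chi|\right),\qquad\beta\in\{\tfrac12,\tfrac34\}.$$
Let $C_0$ be the space of continuous functions on $\{\rho\ge0\}$ that vanish at infinity, with the supremum norm. We take
$$\mathfrak m\in\mathcal M=\mathcal X\times\mathcal X\times\mathcal Y\times C_0,\qquad f\in\mathcal E=\mathcal E_{1/2}.$$
Functions in $\mathcal X$ are $C^{1/2}$ up to $\rho=0$, so (4.5) makes sense.

For $\gamma>0$, the coordinates $x/\gamma$ identify these spaces for different $\gamma$, with equivalent norms that vary continuously. In these coordinates the equations depend analytically on $\gamma$, $\omega$ and $\mu$.

Replacing $g$ by $c^2g$ replaces $\mu$ by $\mu/c$. We may therefore normalize $\mu^2-\omega^2=1$. The *weak-field regime* is
$$\omega=\epsilon^{-1},\qquad\mu^2=\omega^2+1,\qquad Z:=2\gamma\omega^2\in[0,2m+4],\qquad\epsilon\ll1.\tag{4.7}$$
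We assume (4.7) except in Sections 7 and 9.2. The constants in $\lesssim$ then depend only on $m$. Note that $\gamma/r\lesssim j$ and $\epsilon^2\lesssim j\langle r\rangle$. Outside (4.7), the same linear estimates hold with constants depending on the parameters.

## 5. Solving for the Metric

### 5.1. Linear Estimates

For $n\ge3$ and $0<\alpha<1$, scaling gives
$$\int_{\mathbb R^n}|x-x'|^{1-n}\rho(x')^{\alpha-2}dx'=C\rho(x)^{\alpha-1}.$$
Let $B\subset\mathbb R^n$ be the ball of radius $r(x)/2$ about $x$. Splitting $\chi$ on $B$ into a Newton potential and a harmonic function, we get
$$\rho|\nabla\chi|(x)\lesssim\tau(x)^\alpha\sup_B\left(|\chi|+\tau^{-\alpha}\rho^2|\Delta_n\chi|\right).\tag{5.1}$$

**Lemma 5.1.** *Each of the following problems has a unique bounded solution that vanishes at infinity.*

1. *$\Delta_n\chi=F$, where $n\in\{3,4,5\}$ and $\rho^2|F|\le W$. Here $\|\chi\|_{\mathcal X}\lesssim1$.*
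2. *$L\chi=F$, where $\rho^2|F|\le jW$. Here $\|\chi\|_{\mathcal Y}\lesssim1$.*
3. *$\Delta_2\chi=F$, where $\rho^2|F|\le W$, with Dirichlet data in $C_0(\mathbb R)$. Here $\chi$ differs from the Poisson integral of the data by $O(W)$.*

*Proof.* Uniqueness follows from the maximum principle.

(1) For dyadic $s$, let $\chi_s$ be the Newton potential of $F\,1_{\{s\le r<2s\}}$. This source is $O(W_0(s)s^{-1/2}\rho^{-3/2})$ and is supported in $|x|\lesssim s$. Therefore
$$|\chi_s|\lesssim W_0(s)\min(1,s/r)^{n-2},\qquad\rho|\nabla\chi_s|\lesssim W_0(s)\tau^{1/2}\min(r/s,s/r).$$
We sum using $W_0(s)\lesssim W_0(r)\max(r/s,s/r)^{1/2}$ and $\sum_{s\ge r}W_0(s)\lesssim\langle r\rangle^{-1/2}$.

(2) On $\mathbb R^5$ we have $p^2L=\mathrm{div}(p^2\nabla)$ with $1\le p\le3$. The Green function of this operator is comparable to $|x-x'|^{-3}$ by [LSW]. The same summation, with $j(s)\le j(r)\max(1,r/s)$, gives $|\chi|\lesssim j\langle r\rangle^{-1/2}$. For the gradient, apply (5.1) to $p\chi$. Here $\Delta_5(p\chi)=pF+\chi\Delta_5p$ and $|\Delta_5p|\lesssim(r\rho)^{-1}$.

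(3) The function $B_\ell=(\rho\ell)^{1/2}(\ell^2+|x|^2)^{-1/2}$ satisfies $-\rho^2\Delta_2B_\ell\ge\frac14B_\ell$. Since $W\sim B_1+B_\gamma$, this provides a barrier. ∎

### 5.2. The Fixed Point

Fix $K\ge1$. From now on $\epsilon$ is small in terms of $K$. The value of $K$ is chosen in Proposition 8.2.

**Proposition 5.2.** *For $\|f\|_{\mathcal E}\le K$, the system (4.1)–(4.5) has a unique solution with $\|\mathfrak m\|\le\epsilon$. It satisfies*
$$\|\mathfrak m\|\lesssim\epsilon^2(Z^2+\|f\|^2),\tag{5.2}$$
*and it is analytic in $(\gamma,f)$ for $\gamma>0$. For $f=0$ and $\gamma>0$, it is a Kerr metric with $\sqrt{M^2-a^2}=\gamma$ and $a/(2M(M+\gamma))=\Omega$.*

*Proof.* Define $\mathcal T(\mathfrak m,f)$ by evaluating the right-hand sides and boundary data on $(\mathfrak m,f)$, and then applying Lemma 5.1. By (3.9),
$$\rho^2\left(|\nabla f|^2+E(1+R^{-2})f^2\right)\lesssim\|f\|^2\langle r\rangle^{-1}W.$$
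Let $\|\mathfrak m\|\le1$. Since $\psi=\epsilon^2e^{-b/2}f$ and $|P|+\mu^2\lesssim\epsilon^{-2}$, the matter terms in (4.1), (4.2) and (4.4) are $O(\epsilon^2\|f\|^2\rho^{-2}W)$. The matter term in (4.3) is $O(\epsilon^2\|f\|^2\rho^{-2}jW)$.

Next, $\omega^2r^2j^2\le\epsilon\min(r^{1/2},1)$. Hence
$$\rho^2|\Theta|\lesssim\omega^2\rho^2\left(\gamma^6r^{-6}+\|v\|^2j^2\langle r\rangle^{-1}\right)\lesssim\left(\epsilon^2Z^2+\epsilon\|v\|^2\right)W.$$
The terms $\nabla b\cdot\nabla\log N$, $\nabla(3b-4u)\cdot\nabla\log y$ and $\nabla u\cdot\nabla\log N$, together with the boundary data, define a linear operator $\mathcal N$ on $\mathcal M$. It is bounded, by (3.9) and $\gamma/r\lesssim j$. It is also strictly triangular in the order $b,u,v,k$. The remaining terms are quadratic in $\mathfrak m$, and are bounded directly by the norms. Thus
$$\mathcal T=\mathcal N\mathfrak m+\mathcal R(\mathfrak m,f),\qquad\mathcal N^4=0,\qquad\|\mathcal R\|\lesssim\|\mathfrak m\|^2+\epsilon^2(Z^2+\|f\|^2).$$
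The map $\mathcal R$ is built from bounded multilinear maps and exponentials. It is therefore analytic, and the same bound holds for complex arguments. Cauchy's estimate on $\|\mathfrak m\|\le2\epsilon$ shows that $(1-\mathcal N)^{-1}\mathcal R$ contracts the ball $\|\mathfrak m\|\le\epsilon$. This gives existence, uniqueness, (5.2) and analyticity.

For Kerr, the Boyer–Lindquist coordinates are $\tilde r=r+M-\gamma$ and $\theta$. With $\Sigma=\tilde r^2+a^2\cos^2\theta$ and $\Pi=(\tilde r^2+a^2)^2-a^2\rho^2$,
$$b=0,\qquad e^{2u}=r^2\Sigma/\Pi,\qquad e^{2k}=\Sigma^2/\Pi,\qquad y(1+v)=1-4M^2(M+\gamma)\tilde r/\Pi.$$
These satisfy (4.5). The functions $u,k,v$ are smooth in $(\gamma/r,\cos\theta,a^2/\gamma^2)$ and vanish at $a=0$. Moreover $u,k=O(\gamma/r)$ and $v=O(\gamma^3/r^3)$. So Kerr lies in $\mathcal M$ for every sub-extremal $a$. In the regime (4.7) we take the small root $a\sim4\gamma^2\Omega$. Then $\|\mathfrak m\|\lesssim a^2/\gamma^2\lesssim\epsilon^2$, and uniqueness applies. ∎

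## 6. Solving for $\psi$

### 6.1. Linear Estimates

**Lemma 6.1.** *Let $\beta\in\{\frac12,\frac34\}$. If $\chi$ is bounded, vanishes at infinity and satisfies $A\chi\le\Lambda\Gamma_\beta$, then $\chi\lesssim\Gamma_\beta$. If $|F|\le\Lambda\Gamma_\beta$, then $A\chi=F$ has a unique solution in $\mathcal E_\beta$, and $\|\chi\|_{\mathcal E_\beta}\lesssim1$.*

*Proof.* Let $\zeta_0=(20+r)^{-5-2\beta}$ and $\zeta=\zeta_0(2-N^{1/2})$. Using (3.8), $\zeta_0'<0$ and $\zeta_0''\le\zeta_0/2$, we find
$$E^{-1}\Delta_3\zeta=(2-N^{1/2})\Big(N^2\zeta_0''+\frac{2(r-\gamma)}{r^2}\zeta_0'\Big)-\frac{\gamma N^{1/2}}{r^2}\zeta_0'-\frac{\gamma^2\zeta_0}{4r^4N^{3/2}}\le\Big(\frac12-\frac{\gamma^2}{8r^4N^{3/2}}\Big)\zeta.$$
Also $\Delta_3R^\beta\le\beta^2ER^{\beta-2}$ and $\nabla R\cdot\nabla\zeta\le0$. So $\Gamma=R^\beta\zeta\sim\Gamma_\beta$ satisfies
$$A\Gamma\ge E\Big(\frac{m^2-\beta^2}{R^2}+\frac12+\frac{\gamma^2}{8r^4N^{3/2}}\Big)\Gamma\gtrsim\Lambda\Gamma.$$
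The last step uses $\rho^{-2}=E(R^{-2}+\gamma^2r^{-4}N^{-2})$ and $\tau\le N$.

For a large constant $C$, the function $(\chi-C\Gamma)_+$ is therefore subharmonic on $\mathbb R^3$. It vanishes at infinity, so it is zero. Existence follows by exhausting $\mathscr B$ with compact domains. The gradient bound follows from (5.1) with $\alpha=\beta/2$, because $\rho^2\Lambda\Gamma_\beta\lesssim\tau^{\beta/2}r^\beta\langle r\rangle^{-3-2\beta}$ by (3.9). ∎

### 6.2. A Compact Equation

Insert the solution of Proposition 5.2 into $\mathcal P$. Write $\mathcal P=\mathcal P_1+\mathcal P_2$, where $\mathcal P_1=e^{2\lambda}(P-\omega^2)$. Since $p^2N^2=1+2\gamma/r+O(\gamma^2/r^2)$, estimate (5.2) gives
$$|\mathcal P_1|\lesssim(Z+\|f\|^2)E(r^{-1}+r^{-1/2}),\qquad|\mathcal P_2|\lesssim\epsilon^2(Z+\|f\|^2)\Lambda.\tag{6.1}$$
One checks separately for $r\le1$ and $r\geq1$ that
$$E(r^{-1}+r^{-1/2})\Gamma_{1/2}\lesssim\Lambda\Gamma_{3/4}.\tag{6.2}$$
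By Lemma 6.1 and a Neumann series, $T(\gamma,f)=(A-\mathcal P_2)^{-1}\mathcal P_1$ maps $\mathcal E$ to $\mathcal E_{3/4}$ with norm $\lesssim Z+\|f\|^2$. The whole system has now been reduced to
$$\mathcal F(\gamma,f):=f-T(\gamma,f)f=0\qquad\text{on }\ \mathcal O=\{0<Z<2m+4,\ \|f\|<K\},$$
and $\mathcal F$ is analytic.

A bounded subset of $\mathcal E_{3/4}$ on which $\Delta_3\chi$ is locally bounded is relatively compact in $\mathcal E$. Indeed, it is precompact in $C^1_{loc}(\mathscr B)$ and uniformly Hölder up to $\rho=0$. Moreover, the ratios of the weights are $R^{1/4}\langle r\rangle^{-1/2}$ and $\rho^{1/8}\langle r\rangle^{-1/2}$, and these are small near the axis and at infinity. Consequently $D_f\mathcal F$ is Fredholm of index zero. Also, the zeros of $\mathcal F$ in each of the sets
$$\mathcal O_i=\{1/i\le Z\le2m+4-1/i,\ \|f\|\le K-1/i\}$$
form a compact set.

**Lemma 6.2.** *There are $c>0$, $C_K$ and a compact set $D\subset\mathscr B$, all independent of $\gamma$ and $\epsilon$, such that every zero of $\mathcal F$ with $f\ne0$ satisfies*
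$$Z+\|f\|^2\ge c,\qquad f_\pm\le C_K\Gamma_{1/2}\sup_Df_\pm,\qquad\|f\|\le C_K\sup_D|f|.$$
*In particular, positivity of $f$ is an open condition on the zero set.*

*Proof.* The first inequality follows from the bound on $T$. For the second, Kato's inequality gives $Af_\pm\le|\mathcal P|f_\pm$. We have $E/\Lambda\lesssim\min(1,\rho^{1/2}r^{3/2})$. So, by (6.1), $|\mathcal P|/\Lambda$ is as small as we wish outside a compact set $D$. Apply Lemma 6.1 and absorb the contribution from outside $D$. The third inequality follows from the second and Lemma 6.1.

Finally, if $f>0$ on $D$, then $f_-=0$. The strong maximum principle then gives $f>0$. ∎

### 6.3. The Linearization on Kerr

Put $\eta=(r-\gamma)/\gamma\in(1,\infty)$. On any Kerr background with $\omega=m\Omega$, Carter's separation of variables gives $A-\mathcal P=Er^{-2}H$, where
$$H=-\partial_\eta(\eta^2-1)\partial_\eta-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{m^2}{\sin^2\theta}+\mathcal V,$$
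$$\mathcal V=(\mu^2-\omega^2)\left((M+\gamma\eta)^2+a^2\cos^2\theta\right)-2M\omega^2\gamma\eta-M^2\omega^2\Big(6-\frac8{\eta+1}\Big).\tag{6.3}$$
We realize $H$ on $L^2(\sin\theta\,d\theta\,d\eta)$ through its quadratic form. For $\mu>\omega$ it has compact resolvent. Its kernel is spanned by separated modes that are regular at the horizon and the axis and decay exponentially. These are the clouds, and they lie in $\mathcal E$. Conversely, $\mathcal E$ is contained in the form domain.

We shall also use the fact that $\rho^me^{-|x|}$ solves
$$\left(-\Delta_3+m^2\rho^{-2}+1-Z/|x|\right)\chi=0\qquad\text{when }Z=2m+2.\tag{6.4}$$
For $Z>2m+2$, the form of this operator is thus negative on some function in $C_c^\infty(\mathscr B)$.

**Lemma 6.3.** *There is exactly one $\gamma_0$ for which $D_f\mathcal F(\gamma_0,0)$ has a non-negative kernel element $f_0\ne0$. The kernel is then $\mathbb Rf_0$, we have $f_0>0$, and $\partial_\gamma D_f\mathcal F(\gamma_0,0)f_0$ is not in the range.*

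*Proof.* Let $e(\gamma)$ be the lowest eigenvalue of $H$. It is simple, and only its eigenfunction has a sign. The quantities $M/\gamma-1$ and $a^2/\gamma^2$ are analytic functions of $(\gamma\Omega)^2=O(\epsilon^2)$ that vanish at zero. Therefore, at fixed $\eta$,
$$|\mathcal V-(r^2-Zr)|+|\gamma\partial_\gamma\mathcal V-2\mathcal V|\lesssim\epsilon^2\langle r\rangle.$$
It follows that $e>0$ for $Z\le1$. By (6.4), $e<0$ for $Z=2m+3$.

Suppose that $e(\gamma)=0$, with normalized eigenfunction $\chi$. Then $\int\mathcal V\chi^2\le-m^2$. Since $\langle r\rangle\le\mathcal V+C$, we get $\int\langle r\rangle\chi^2\lesssim1$. Hence
$$\gamma e'(\gamma)=\int\gamma\partial_\gamma\mathcal V\,\chi^2\le-2m^2+O(\epsilon^2)<0.$$
So $e$ has exactly one zero. If the last assertion failed, then $Hf_1=(\partial_\gamma\mathcal V)f_0$ would have a solution $f_1\in\mathcal E$. Pairing with $f_0$ would give $e'(\gamma_0)=0$. ∎

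## 7. Boundary Conditions and Regularity

**Proposition 7.1.** *Let $\gamma\ge0$ and $\mu>\omega>0$. Suppose that $(\mathfrak m,f)\in\mathcal M\times\mathcal E_{3/4}$ solves (4.1)–(4.6), with $f\neq0$. Then $(g,\Psi)$ is a hairy black hole if $\gamma>0$, and a boson star if $\gamma=0$.*

*Proof.* The solution is smooth in $\mathscr B$ by elliptic regularity. The gradients of $b$, $u$ and $v$ are $O(\rho^{-1/2})$. For $v$ with $\gamma=0$, this comes from Lemma 5.1(1), since then $L=\Delta_5$. By Lemma 5.1(3) and interior estimates, $\nabla k=O(\rho^{-1/2})$ as well.

For $\gamma>0$ we use the conformal coordinates $(\xi,\theta)$, where $\eta=\cosh\xi$ and $N=\tanh(\xi/2)$. In these coordinates the equations keep their form, with $E$ replaced by $r^2$ and $\Delta_n$ replaced by
$$\partial_\xi^2+\partial_\theta^2+(n-2)(\coth\xi\,\partial_\xi+\cot\theta\,\partial_\theta).$$
Up to a smooth vector field, this is the Laplacian on $\mathbb R^{n-1}\times\mathbb R^{n-1}$ acting on functions of the two radii. By symmetry we work in $\theta\le2$, and we put $d=\min(\xi,\theta)$.

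Let $\mathcal C^i$ denote the functions whose even extension in $\xi$ and $\theta$ is locally $C^{i,1/4}$. Equivalently, their lifts to these product spaces are locally $C^{i,1/4}$. Near axis points away from the horizon, and everywhere if $\gamma=0$, the same arguments can be run in $(\rho,z)$, with $\rho$ in place of $\theta$ and $d$.

*Step 1: two derivatives.* We start from
$$|\nabla b|+|\nabla u|+|\nabla v|\lesssim d^{-1/2},\quad|\psi|\lesssim\theta^{3/4},\quad|\nabla\psi|\lesssim d^{-5/8},\quad|k-b|\lesssim\theta^{1/2}.$$
The last bound uses (4.5). Also, $\Theta$ is bounded. For $n\ge3$, a bounded function whose Laplacian is $O(d^{-\alpha})$ with $0<\alpha<1$ is $C^{1,1-\alpha}$, by Morrey's estimate for the Newton potential.

Since $\Delta_4e^b=O(d^{-1/2})$, we get $b\in C^{1,1/2}$. Then $\xi^{-1}\partial_\xi b=O(d^{-1/2})$, so (4.2) gives $u\in C^{1,1/2}$. In the same way, (4.3) gives $v\in C^{1,1/2}$.

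The Laplacian of $e^{im\phi}\psi$ on $\mathbb R^2\times\mathbb R^2$ is $O(|k-b|\theta^{-2}|\psi|+|\nabla\psi|+|\psi|)=O(d^{-3/4})$. So $e^{im\phi}\psi\in C^{1,1/4}$, and hence $|\nabla\psi|^2$ and $\psi^2/\theta^2$ lie in $\mathcal C^0$.

Schauder theory now gives $b,u,v\in\mathcal C^2$, in this order. The right-hand side of (4.4) is then in $\mathcal C^0$. Thus $k$ is $C^2$ up to the boundary, except possibly at the two poles.

*Step 2: $h=0$.* Near the open axis, $\log(\sqrt EN)=O(\rho^2)$. Near the open horizon, $\sqrt ER=4\gamma+O(\rho^2)$. There $\nu-\log\rho$ is $C^2$, and the two terms of order $1/\rho$ in (3.7) cancel. So $h$ extends continuously to $\rho=0$, $z\ne\pm\gamma$, with
$$h=-2ie^b\partial(k-b)\ \text{ on the axis},\qquad h=-2ie^b\partial(k-2u)\ \text{ on the horizon}.\tag{7.1}$$
By (4.5), these values are real. Schwarz reflection extends $h$ holomorphically to $\mathbb C\setminus\{\pm\gamma\}$.

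Now subtract from (3.7) the same expression for Schwarzschild, which is zero. The remaining terms are $O(\rho^{-1/2})$ throughout $\mathscr B$. For $\rho\,\partial^2b$ this holds in the mean over discs of radius $\rho/2$, by the interior $H^2$ estimate. That suffices, because $h$ is holomorphic. Hence $|h|\lesssim|\rho|^{-1/2}$.

Averaging over discs that avoid $\pm\gamma$ gives $|h|\lesssim\mathrm{dist}(\cdot,\{\pm\gamma\})^{-1/2}$. The singularities are therefore removable, and $h\equiv0$ by Liouville's theorem. So (1.1) holds over $\mathscr B$.

*Step 3: smoothness.* The real part of (7.1) now shows that the normal derivative of $k$ vanishes. The even extension of $k$ is bounded and solves (4.4) away from the corner. Hence it solves (4.4) across the corner, and $k\in\mathcal C^2$.

The function $\tilde\psi=\psi/\sin^m\theta$ lies in $H^1_{loc}(\mathbb R^2\times\mathbb R^{2m+2})$. There it is a weak solution of
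$$\begin{aligned}&\left(\partial_\xi^2+\coth\xi\,\partial_\xi+\partial_\theta^2+(2m+1)\cot\theta\,\partial_\theta+\nabla b\cdot\nabla\right)\tilde\psi\\&\qquad=\Big(m(m+1)-m\cot\theta\,\partial_\theta b+m^2\frac{e^{2k-2b}-1}{\sin^2\theta}+r^2e^{2k-2u}(\mu^2-P)\Big)\tilde\psi.\end{aligned}\tag{7.2}$$
The coefficient on the right is in $\mathcal C^0$, so $\tilde\psi\in\mathcal C^2$. Suppose that all five unknowns lie in $\mathcal C^i$, $i\geq2$. Then (4.1)–(4.4) and (7.2), taken in this order, place them in $\mathcal C^{i+1}$. So they are all smooth functions of $\xi^2$ and $\theta^2$.

With $\phi'=\phi-\Omega t$, we have $\Psi=e^{im\phi'}\sin^m\theta\,\tilde\psi$ and
$$g=-N^2e^{2u}dt^2+r^2e^{2k-2u}(d\xi^2+d\theta^2)+R^2e^{2b-2u}\left(d\phi'+\Omega y(1+v)\,dt\right)^2.$$
By (4.5), $\kappa=e^{2u-k}/(4\gamma)$ is a positive constant on the horizon, and $k=b$ on the axis. In the coordinates
$$(\xi\sinh\kappa t,\ \xi\cosh\kappa t,\ \theta\cos\phi',\ \theta\sin\phi'),$$
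the expressions $d\xi^2-\kappa^2\xi^2dt^2$, $\xi^2dt$, $d\theta^2+\theta^2d\phi'^2$, $\theta^2d\phi'$ and $\theta^me^{im\phi'}$ are smooth. Hence $g$ and $\Psi$ extend smoothly to the axis and to a bifurcate horizon with surface gravity $\kappa$. If $\gamma=0$, they extend smoothly to $\mathbb R^4$.

*Step 4: asymptotic flatness.* The preceding estimates are uniform on unit balls at large $r$. There $\mu^2+S-P\ge c>0$. So the maximum principle applied to (3.6) gives exponential decay of $\psi$. By interpolation, all derivatives of $e^{im\phi}\psi$ decay exponentially too.

In the rest of this step, each derivative of an $O(\cdot)$ term gains a power of $r$. Equation (3.2) gives $b=O(r^{-2})$. Up to exponentially small terms,
$$\Delta_3\nu+\nabla b\cdot\nabla\nu=\tfrac12\Theta,\qquad\Delta_5w+\nabla(3b-4\nu)\cdot\nabla w=0.$$
The norms and rescaled interior estimates give $\nu=O(r^{-1/2})$ and $w=O(r^{-3/2})$. Newton potential estimates improve these successively to $w=O(r^{-2})$, $\nu=O(r^{-1})$, $w=O(r^{-3}\log r)$ and $w=O(r^{-3})$.

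Finally, $h=0$ gives $\nabla(\lambda+\nu-b)=\rho\,O(r^{-4})$. Since $\lambda+\nu-b$ vanishes on the axis, it equals $\rho^2O(r^{-4})$. In Cartesian coordinates, $g$ is therefore the Minkowski metric plus $O(r^{-1})$, with off-diagonal terms $O(r^{-2})$. ∎

## 8. The Newtonian Limit

### 8.1. An A Priori Bound

In this subsection $\gamma=0$, integrals are over $\mathbb R^3$, and $Z\in[0,2m+4]$ is a free parameter. Consider
$$\left(-\Delta_3+m^2\rho^{-2}+1\right)f=Uf,\qquad U=\frac Z{|x|}+V,\qquad V=\frac1{4\pi|x|}*f^2.\tag{8.1}$$
For $m=Z=0$, positive solutions are radial [MZ], and a priori bounds for related equations are proved in [L]. Radial symmetry is not available here.

**Proposition 8.1.** *There is $K_0(m)$ such that every positive solution $f\in\mathcal E$ of (8.1) that is even in $z$ satisfies $\|f\|\le K_0$.*

*Proof. Step 1: local bounds.* Since $f>0$, every $\chi\in C_c^\infty(\mathbb R^3\setminus\{\rho=0\})$ satisfies
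$$\int U\chi^2\le\int|\nabla\chi|^2+(1+m^2\rho^{-2})\chi^2.$$
Take for $\chi$ a unit bump centred within distance $2$ of $x$ and at distance at least $2$ from the axis. This gives
$$\int\frac{f^2(x')}{1+|x-x'|}\,dx'\lesssim1\qquad\text{for all }x.\tag{8.2}$$
On unit balls, $f$ is therefore bounded in $L^2$ and $U$ is bounded in $L^{5/2}$. The function $\Phi=e^{im\phi}f\in H^1(\mathbb R^3)$ solves $-\Delta\Phi+\Phi=U\Phi$. Moser's local estimate and the $W^{2,5/2}$ estimate then yield
$$\|f\|_{C^{4/5}}+\|V\|_{C^1}\lesssim1,\qquad f\lesssim\rho^{4/5}.$$
In particular, $f\nabla U$ is bounded in $L^2$ on unit balls.

*Step 2: monotonicity in $z$.* We use moving planes, as in [MZ]. For $t>0$, let a superscript $t$ denote reflection in $z=t$. On $\{z>t\}$ put $\chi=(f-f^t)_+$, $\zeta=(V-V^t)_+$ and $G_t=\{\chi>0\}$. Since $|x|\geq|x^t|$ there, testing the equations gives
$$\int|\nabla\chi|^2\le\int(U-1)\chi^2+f\chi\zeta,\qquad\int|\nabla\zeta|^2\le2\int f\chi\zeta.$$
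By the Sobolev inequality, either $G_t=\emptyset$ or
$$\|(U-1)_+\|_{L^{3/2}(G_t)}+\|f\|^2_{L^{3/2}(G_t)}\gtrsim1.\tag{8.3}$$
So $G_t$ is empty for large $t$. Emptiness is clearly a closed condition.

If $G_t=\emptyset$, then $U\le U^t$ on $\{z>t\}$. By the strong maximum principle, either $f<f^t$ off the axis or $f\equiv f^t$. In the second case the even function $f$ would be periodic in $z$, which is impossible. Thus $1_{G_{t'}}\to0$ almost everywhere as $t'\to t$, and (8.3) fails for $t'$ near $t$. So emptiness is also an open condition. It follows that $f$ is non-increasing in $|z|$.

*Step 3: uniform decay.* Suppose that $f(x_0)\ge\delta$. Then $f\ge\delta$ on the circle about the axis through $x_0$, and on the vertical segment from $x_0$ to $z=0$. One of these has diameter at least $|x_0|/2$. By Step 1, $f\ge\delta/2$ on a tube of radius $c(\delta)$ around it. Then (8.2) bounds $\log|x_0|$ in terms of $\delta$. Hence $f\le\delta$ for $|x|\ge R_\delta$, where $R_\delta$ does not depend on $f$.

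*Step 4: the total mass.* Let $I=\int f^2$ and $\mathsf T=\int|\nabla\Phi|^2$. The energy and virial identities are
$$\mathsf T+I=\int\frac{Zf^2}{|x|}+\int Vf^2,\qquad2\mathsf T=\int\frac{Zf^2}{|x|}+\frac12\int Vf^2.$$
They give $I\le3\mathsf T$.

Regard $F=\rho^{-m}f$ as a function on $\mathbb R^n$, where $n=2m+3$. Normalize the measure so that $\int_{\mathbb R^n}F^2=I$. Then $\int_{\mathbb R^n}|\nabla F|^2=\mathsf T$, and $F\in H^2(\mathbb R^n)$ solves $-\Delta F+F=UF$. Choose a Cartesian direction with $\mathsf T_i:=\int F_i^2\ge\mathsf T/n$, where $F_i=\partial_iF$.

Differentiate the equation, test with $F_i$, and use the ground state representation. This gives
$$\int(\partial_iU)FF_i=\int|\nabla F_i|^2+(1-U)F_i^2\ge\int F^2\left|\partial_i(F_i/F)\right|^2\ge\frac{4\mathsf T_i^2}I.$$
The last step is the Cauchy–Schwarz inequality applied to $\int F^2\partial_i(F_i/F)=-2\mathsf T_i$. The left side is at most $\|f\nabla U\|_{L^2}\mathsf T_i^{1/2}$. Therefore $16\mathsf T_i^3\le I^2\int f^2|\nabla U|^2$, and so
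$$I\lesssim\int f^2|\nabla U|^2\le C_\delta+C\delta^2\Big(1+\int|\nabla V|^2\Big)\le C_\delta+C'\delta^2(1+I).$$
Here we used Steps 1 and 3, and $\int|\nabla V|^2=\int Vf^2\lesssim I$. Choosing $\delta$ small gives $I\lesssim1$.

*Step 5: conclusion.* For any $\ell>0$ we have $V(x)\lesssim I/\ell+\ell^2\sup_{B_\ell(x)}f^2$. So $U\le\frac12$ outside a fixed ball. The maximum principle gives $f\lesssim e^{-|x|/2}$. Hence $Uf\lesssim\Lambda\Gamma_{1/2}$, and Lemma 6.1 completes the proof. ∎

### 8.2. Confinement of Positive Solutions

**Proposition 8.2.** *Let $K=K_0+2$. For $\epsilon$ sufficiently small, every zero of $\mathcal F$ in $\mathcal O$ with $f>0$ satisfies $\|f\|\le K-1$ and $Z\le2m+3$.*

*Proof.* Otherwise there are counterexamples $(\gamma_i,f_i)$ with $\epsilon_i\to0$. Pass to a subsequence along which $Z_i\to Z$ and $\|f_i\|\to c$.

The functions $f_i/\|f_i\|$ are bounded in $\mathcal E_{3/4}$. So we may assume that they converge in $C^1_{loc}(\mathscr B)$ to some $\hat f\ge0$. We have $\gamma_i\to0$ and $R\lesssim\rho+\gamma_i$. The suprema defining their $\mathcal E$-norms are therefore attained in a fixed compact subset of $\mathscr B$. Hence $\|\hat f\|=1$ in the norm for $\gamma=0$.

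By (5.2), the functions $-2\epsilon_i^{-2}u_i$ are bounded in $\mathcal X$. We may assume that they converge locally to a bounded function $V$ that vanishes at infinity. On compact subsets of $\mathscr B$, the quantities $b_i$, $k_i$ and $j$ are $O(\epsilon_i^2)$, while $v_i=O(\epsilon_i^4)$ and $\Theta=O(\epsilon_i^6)$. So (4.2) gives $-\Delta_3V=c^2\hat f^2$, and $\mathcal P\to Z/|x|+V$ locally.

Thus $\hat f$ is a positive solution of the first equation in (8.1), with $V\ge0$. By (6.4), $Z\le2m+2$. If $c>0$, then $c\hat f$ solves (8.1), and so $c\le K_0$. This is a contradiction. ∎

## 9. Proof of the Main Results

### 9.1. The Global Curve

*Proof of Theorem 1.1.* By Section 6.2 and Lemma 6.3, Theorem A.1 applies to $\mathcal F$. It gives a curve $\mathfrak c(s)=(\gamma(s),f(s))$ issuing from $(\gamma_0,0)$. By Lemma 6.2, $f(s)>0$ for small $s>0$.

Suppose that positivity first fails at $s_*>0$. Positivity is open, so the strong maximum principle forces $f(s_*)=0$. By compactness, $f(s)/\|f(s)\|$ subconverges to a non-negative kernel element as $s\uparrow s_*$. Lemma 6.3 then gives $\mathfrak c(s_*)=(\gamma_0,0)$.

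By local uniqueness, $\mathfrak c(s)=\mathfrak c(s')$ for $s$ just below $s_*$, where $s'>0$ and $s'\to0$ as $s\uparrow s_*$. The differences $s-s'$ are less than $s_*$ and tend to $s_*$. But for $s$ outside a discrete set they must be multiples of a fixed period. This is impossible.

Hence $f(s)>0$ for all $s>0$, and the curve is not periodic. It therefore leaves every $\mathcal O_i$. By Proposition 8.2, this means that $\gamma(s)\to0$. By Proposition 7.1, each $\mathfrak c(s)$ with $s>0$ is a hairy black hole.

The Komar angular momentum of the surface generated by a meridian curve is the flux of $-\pi\sigma^3e^{-4\nu}\nabla w$ through that curve. Integrating (3.4) gives $J=J_H+mQ$, where
$$J_H=24\pi\Omega\gamma^3\int_0^\pi e^{3b-4u}(1+v)\big|_{r=2\gamma}\sin^3\theta\,d\theta,\qquad Q=2\pi\omega\int_{\mathscr B}p\,e^{b-2u+2\lambda}(1+v)\psi^2\rho\,d\rho\,dz.$$
Both are continuous along the curve and positive for $s>0$. So $q=mQ/(J_H+mQ)$ is continuous, $q(0)=0$, and $0<q<1$ for $s>0$.

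As $s\to\infty$, we have $J_H=O(\gamma^3)$, and the horizon area is $O(\gamma^2)$. On the other hand $Z\to0$, so Lemma 6.2 bounds $\sup_Df$ from below. With the gradient bound on $f$, this bounds $Q$ from below. Thus $q\to1$.

Finally, let $s_i\to\infty$. Our bounds are uniform in $\gamma$, so a subsequence converges smoothly in $\mathscr B$. The limit solves (4.1)–(4.4) and (4.6) with $\gamma=0$. The weights converge pointwise, so $b,u\in\mathcal X$, $v\in\mathcal Y$ and $f\in\mathcal E_{3/4}$. Moreover $f\ne0$.

The Dirichlet data of $k_i$ are uniformly bounded, and they converge to $b(0,z)$ for $z\ne0$. By Lemma 5.1(3), $k$ is therefore the Poisson integral of $b(0,\cdot)$ plus $O(W)$. So $k\in C_0$ and (4.5) holds. By Proposition 7.1, the limit is a boson star, and (3.4) gives $J=mQ>0$.

Once $h=0$ is known, Steps 1 and 3 of that proposition are local. They give bounds uniform in $i$ away from $x=0$, and hence the stated convergence. ∎

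### 9.2. Bifurcation From an Arbitrary Kerr Spacetime

*Proof of Theorem 1.3.* In each parity class, the lowest eigenvalue of $H$ is simple and strictly increasing in $\mu$. It is positive for large $\mu$. It is negative for $\mu$ near $\omega$, because of the term $-2M\omega^2\gamma\eta$ in (6.3). So simple clouds of both parities exist (compare [S]).

Fix a simple cloud, with parameters $\mu_0$ and $\omega_0$. Scale so that $\mu_0^2-\omega_0^2=1$, and freeze $\gamma$ and the weights. Let $\mathcal E$ now consist of functions with the parity of $\hat\psi$. The map $\mathcal T$ is analytic in $(\mathfrak m,f,\omega,\mu)$. We treat $\omega$ as an unknown and solve
$$\mathfrak m=\mathcal T(\mathfrak m,f;\omega,\mu),\qquad J_H=J_H^{\rm Kerr}.\tag{9.1}$$
We claim that the linearization in $(\mathfrak m,\omega)$ at Kerr is invertible.

*The linearization is Fredholm of index zero.* Order the unknowns as $b,u,v,k$. The only entries of $D_{\mathfrak m}\mathcal T$ on or above the diagonal come from $\Theta$ in (4.2), and from the variation of $v$ in the term of (4.3) containing $\nabla u$. Compared with the weights of Lemma 5.1, these sources gain the factors $\rho^{3/2}\langle r\rangle^{-7/2}$ and $\rho^{1/2}\langle r\rangle^{-3/2}$, respectively.

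These entries are therefore norm limits of operators whose sources have compact support in $\mathscr B$. The latter operators are compact, by $W^{2,p}$ estimates and the decay of the Green functions. So $1-D_{\mathfrak m}\mathcal T$ is an invertible triangular operator plus a compact one.

*The linearization is injective.* This is Carter's argument [C]. Denote an element of the kernel by dots. Equation (4.1) gives $\dot b=0$. In vacuum, put $X=\rho^2e^{-2\nu}$ and $dY=\rho^{-1}X^2*dw$. Then $(X,Y)$ is a harmonic map from $\mathbb R^3\setminus\{\rho=0\}$ to the hyperbolic plane [We], and $(\dot X,\dot Y)$ is a Jacobi field along it. Consequently $(\dot X^2+\dot Y^2)/X^2$ is subharmonic.

Our norms give $|\nabla\dot Y|\lesssim R^2\langle r\rangle^{-3/2}$. So $\dot Y$ is constant on each half-axis. The two constants differ by a multiple of $\dot J_H=0$, and we take both to be zero. Integrating along the curves of constant $r$ gives $|\dot Y|/X\lesssim\langle r\rangle^{-1/2}$. Also $\dot X/X=-2\dot u=O(\langle r\rangle^{-1/2})$.

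The maximum principle now gives $\dot X=\dot Y=0$. Then $\dot u=0$ and $\dot w=0$. Evaluating $\dot w$ on the horizon gives $\dot\omega=0$, and then $\dot v=\dot k=0$. This proves the claim.

Thus (9.1) determines $(\mathfrak m,\omega)$ analytically in terms of $(\mu,f)$. It remains to solve $f=A^{-1}\mathcal Pf$. At $(\mu_0,0)$ we have $\mathcal P=E(1-\mathcal V/r^2)=O(E/r)$. So $A^{-1}\mathcal P$ is compact, by (6.2). The kernel of the linearization is $\mathbb R\hat\psi$. Transversality holds as in Lemma 6.3, since $\partial_\mu\mathcal V>0$.

Theorem A.1(i) gives an analytic curve with masses $\mu_\delta$. Along it, $\mathcal P$ differs from its Kerr value by $o(1)\Lambda$. Hence $f_\delta\in\mathcal E_{3/4}$, as in Section 6.2, and Proposition 7.1 applies. Multiplying $g_\delta$ by $(\mu_\delta/\mu_0)^2$ makes the mass constant. ∎

### 9.3. Excited States

*Proof of Theorem 1.4.* We first find a simple cloud with $n$ radial nodes. We work in the regime (4.7), with the range of $Z$ replaced by $|Z-2(m+n+1)|\le\frac14$. Put $s=\gamma\eta$. By (6.3), $H=B+c+H_\theta$, where
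$$B=-\partial_s(s^2-\gamma^2)\partial_s+s^2-Z's+\frac{8M^2\omega^2\gamma}{s+\gamma}\quad\text{on }L^2(\gamma,\infty),$$
$$Z'=2M(\omega^2-1)=Z+O(\epsilon^2),\qquad c=M^2(1-6\omega^2)=-\tfrac32Z^2\epsilon^2+O(\epsilon^4).$$
The angular operator $H_\theta$ has simple eigenvalues $\ell(\ell+1)+O(\epsilon^6)$, for $\ell\ge m$.

Let $e_0<e_1<\cdots$ be the eigenvalues of $B$. We compare $B$ with the hydrogen operator $B^0=-\partial_ss^2\partial_s+s^2-Z's$ on $L^2(0,\infty)$. The negative spectrum of $B^0$ consists of the eigenvalues $-l_i(l_i+1)$, where $l_i=Z'/2-i-1>0$. The corresponding eigenfunctions $\chi_i$ are $s^{l_i}e^{-s}$ times polynomials.

Translating $s$ by $\gamma$ shows that $B\ge B^0-Z'\gamma$ as forms. By the min–max principle,
$$e_i\ge-l_i(l_i+1)-O(\epsilon^2)\quad(i<m+n),\qquad e_i\geq-\tfrac12\quad(i\ge m+n).$$
For $i<m+n$ we have $l_i>\frac34$. Therefore
$$\|(B+l_i(l_i+1))\chi_i\|_{L^2(\gamma,\infty)}\lesssim\gamma^2\|\chi_i''\|_{L^2(\gamma,\infty)}+\epsilon^4=O(\epsilon^{5/2}).$$
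Together with the lower bounds, this gives $e_i=-l_i(l_i+1)+O(\epsilon^{5/2})$ for $i<m+n$.

A zero eigenvalue of $H$ with labels $(i,\ell)$ thus requires $i<m+n$, $\ell\le m+n$ and
$$l_i=\ell+\frac c{2\ell+1}+O(\epsilon^{5/2}).$$
The numbers $l_i$ differ by integers, and $|c|\sim\epsilon^2$. So for each $\gamma$, at most one pair $(i,\ell)$ can occur. The eigenvalue with labels $(n,m)$ changes sign as $Z$ crosses our interval. At a zero of it we obtain a simple cloud. Its radial factor changes sign $n$ times, and its angular factor is $\sin^m\theta$ times a function that is positive on $[0,\pi]$.

Apply Theorem 1.3 to this cloud. Choose $n+1$ arcs $r=r_i$ on which $\hat\psi$ has alternating signs. The functions $\psi_\delta/(\delta\sin^m\theta)$ are bounded in $L^2_{loc}(\mathbb R^2\times\mathbb R^{2m+2})$. They solve (7.2) with uniformly bounded coefficients. So they converge to $\hat\psi/\sin^m\theta$ uniformly on these arcs, up to the axis.

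For small $\delta$, the function $\psi_\delta$ therefore has alternating signs on $n+1$ arcs, each of which separates $\mathscr B$. This gives the stated number of components. A final rescaling produces any prescribed $\mu$. ∎

## Appendix A. Analytic Bifurcation

The following statement combines results of Crandall–Rabinowitz [CR] and Dancer [D], in the form given in [BT, Theorems 8.3.1 and 9.1.1]. See [CSV] for this formulation of the compactness hypothesis.

**Theorem A.1.** *Let $X$ be a real Banach space and let $\mathcal O\subset\mathbb R\times X$ be open. Let $\mathcal F:\mathcal O\to X$ be real-analytic, with $\mathcal F(\gamma,0)=0$. Suppose that $D_f\mathcal F(\gamma_0,0)$ is Fredholm of index zero with kernel $\mathbb Rf_0\ne0$, and that $\partial_\gamma D_f\mathcal F(\gamma_0,0)f_0$ is not in its range.*

*(i) Near $(\gamma_0,0)$, the zeros of $\mathcal F$ are the line $f=0$ and an analytic curve $\mathfrak c(s)=(\gamma_0+O(s),\,sf_0+O(s^2))$.*

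*(ii) Suppose also that $D_f\mathcal F$ is Fredholm of index zero at every zero. Suppose that $\mathcal O$ is exhausted by closed bounded sets $\mathcal O_i$, in each of which the zeros form a compact set. Then $\mathfrak c$ extends to a continuous curve of zeros on $[0,\infty)$. This curve either eventually leaves each $\mathcal O_i$, or is periodic with least period $s_0>0$. Moreover, there is a set $\mathcal S$ without accumulation points with the following property. If $\mathfrak c(s)=\mathfrak c(s')$ with $s\ne s'$ and $s\notin\mathcal S$, then $\mathfrak c$ is periodic and $s-s'\in s_0\mathbb Z$.*

In [BT] the parameter ranges over $\mathbb R$ and is assumed to be non-constant on the local curve. The first condition is arranged by an analytic reparametrization of our interval. The second is arranged by adding a suitable linear functional of $f$ to the parameter. This changes $D_f\mathcal F$ by an operator of rank at most one, and preserves the hypotheses.
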